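\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{proposition}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corollary}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Fol}{Fol}
\DeclareMathOperator{\Isom}{Isom}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}

\title{Uniform Growth in Nonpositive Curvature and Rank Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $S$ be a finite generating set of a group $\Gamma$, and let $B_S(k)$ be the set of products of at most $k$ elements of $S\cup S^{-1}$. The growth of these balls is measured by the entropies
$$\Ent_S(\Gamma)=\lim_{k\to\infty}\frac1k\log|B_S(k)|,\qquad \Ent(\Gamma)=\inf_S\Ent_S(\Gamma).$$
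Gromov asked whether $\Ent_S(\Gamma)>0$ forces $\Ent(\Gamma)>0$, a property called uniform exponential growth. Wilson \cite{Wi} found counterexamples, and a finitely presented one is now known \cite{SS}. The implication does hold for hyperbolic groups \cite{Ko}, elementary amenable groups \cite{Os} and linear groups \cite{EMO,Br2}.

Besson, Courtois and Gallot \cite{BCG} proved that a finitely generated discrete group of isometries of an $n$-dimensional Cartan--Hadamard manifold with curvature $-a^2\le K\le-1$ is virtually nilpotent or has entropy at least $C(n,a)>0$. Breuillard and Fujiwara \cite{BF} extended this to Gromov hyperbolic spaces with bounded packing. Short free subgroups were found in the torsion-free case in \cite{DKL,CS}, and product sets were estimated in \cite{WY}. When flats are present, the results known to us require more structure: a linear representation, suitable actions on hyperbolic spaces \cite{BF,WY,ANS}, or a cubulation \cite{KS,GJN}.

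Here we allow flat planes, with no such structure. Let $X$ be an $n$-dimensional Cartan--Hadamard manifold such that
\begin{equation}\label{hyp}\tag{$*$}
\begin{gathered}
-a^2\le K\le0,\ \text{and every $3$-dimensional subspace of a tangent space}\\
\text{contains at least one plane of curvature}\le-1.
\end{gathered}
\end{equation}
Besides the entropy we bound the F\o lner constant
$$\Fol(S)=\inf_\nu\max_{s\in S}\|s\nu-\nu\|_1,$$
where $\nu$ runs over the finitely supported probability measures on $\langle S\rangle$. A lower bound independent of $S$ is called uniform non-amenability \cite{A+}. It implies uniform exponential growth. Indeed, the weights $e^{-c|\gamma|_S}$ of \cite{BCG}, with $c>\Ent_S(\Gamma)$, give after truncation
\begin{equation}\label{folent}
\Ent_S(\Gamma)\ge\log(1+\Fol(S)).
\end{equation}

\begin{theo}\label{main}
There is $C(n,a)>0$ with the following property. Let $X$ satisfy \eqref{hyp} and let $\Gamma$ be a finitely generated discrete subgroup of $\Isom(X)$. If $\Gamma$ is not virtually nilpotent, then $\Ent(\Gamma)\ge C(n,a)$. If $\Gamma$ is not amenable, then $\Fol(S)\ge C(n,a)$ for every finite generating set $S$.
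\end{theo}

\begin{remark}
Elliptic and parabolic elements are allowed. Condition \eqref{hyp} holds in the setting of \cite{BCG}. After scaling, it also holds for products of two pinched manifolds and for symmetric spaces of noncompact type and rank two. If $X$ satisfies \eqref{hyp} and $K\le-b^2<0$, our bound is independent of the pinching $a/b$.
\end{remark}

The proof applies to singular spaces as well.

\begin{theo}\label{cat}
Let $\Lambda$ act properly and cocompactly by isometries on a proper CAT(0) space $X$ containing no $3$-flat. There is $C>0$ such that every subgroup $\Gamma=\langle S\rangle$ of $\Lambda$, with $S$ finite, is virtually abelian or satisfies $\Fol(S)\ge C$ and $\Ent(\Gamma)\ge C$. If $\dim X\le2$, then $C$ depends only on the largest order of a finite subgroup of $\Lambda$.
\end{theo}

Thus one absolute constant serves for all torsion-free two-dimensional CAT(0) groups. For square complexes the entropy bound is due to Kar and Sageev \cite{KS}. Stadler's rank rigidity theorem \cite{St} gives a Tits alternative for $\Lambda$ itself, with no uniformity in $S$.

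We do not use ping-pong. We show that a non-amenable set of isometries cannot have small displacement on a large, almost flat disc, because its iterated commutators would reach the Margulis scale. Next we show that a set with small F\o lner constant preserves a line in a rescaled limit. Comparing such lines at two scales gives a contradiction. The shrinking of commutators goes back to Zassenhaus and Margulis. The second step adapts the use of affine Busemann functions by Adams and Ballmann \cite{AB}, and adds to it the distances to random geodesics.

One would like to have Theorem \ref{main} for all $X$ with $-a^2\le K\le0$; by scaling, the constant would then depend on $n$ alone. We do not prove this. The rank condition is used in an essential way in Proposition \ref{tree} and Lemma \ref{affine}. Also, unlike that of \cite{BCG}, our constant is not explicit.

\section{Preliminaries}

\subsection{Displacement and ultralimits}

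CAT(0) spaces are assumed complete, and distances are denoted by $\rho$. We use the following facts from \cite{BH}. For a set $T$ of isometries, the function
$$L(T,x)=\sup_{t\in T}\rho(x,tx)$$
is convex. A group with a bounded orbit has a fixed point. The flats parallel to a given $k$-flat fill a closed convex set $\R^k\times Y$, its \emph{parallel set}, on which the isometries preserving the parallel class act factorwise.

The dimension of a CAT(0) space is the supremum of the topological dimensions of its compact subsets. It is at most $1$ exactly when the space is a \emph{tree}, meaning that all triangles are tripods \cite{Kl,CL}.

Fix a non-principal ultrafilter on $\mathbb N$. Limits, the symbols $o$ and $O$, and the words ``almost all'' refer to it. Given CAT(0) spaces $X_i$, points $x_i\in X_i$ and numbers $\lambda_i>0$, we write
$$Z=\lim(X_i,x_i,\lambda_i)$$
for the ultralimit of the pointed spaces $(X_i,\rho/\lambda_i,x_i)$. It is a CAT(0) space. Suppose that $T_i$ are finite sets of isometries with $L(T_i,x_i)=O(\lambda_i)$. The sequences $t_i\in T_i$ then define a set of isometries of $Z$, denoted $T$, and $L(T,z)=\lim L(T_i,z_i)/\lambda_i$ whenever $z=\lim z_i$.

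Let $c_i\subset X_i$ be non-empty closed convex sets, let $w=\lim w_i\in Z$, and put
$$b_c(z)=\lim\big(\rho(z_i,c_i)-\rho(w_i,c_i)\big)/\lambda_i .$$
The shortest segments from $w_i$ to $c_i$ converge to a segment or to a ray. Accordingly $b_c$ is, up to a constant, the distance to $\lim c_i$ or the Busemann function of the ray. If this segment or ray is not a point, let $v_c$ be its direction at $w$. By the first variation formula,
\begin{equation}\label{variation}
\text{the derivative of $b_c$ at $w$ in a direction $v$ is }-\cos\angle(v,v_c).
\end{equation}

\subsection{Grids}

A $k$-dimensional \emph{$R$-grid of mesh $s$} in $X$ is a map $F:\{0,\dots,R\}^k\to X$ such that
$$\big|\rho(F(u),F(v))-s|u-v|\big|\le s/R\quad\text{for all }u,v.$$
An $(R+1)$-grid of mesh $s$ in $\lim(X_i,x_i,\lambda_i)$ gives an $R$-grid of mesh $s\lambda_i$ in almost all $X_i$. Likewise, an $(R+1)$-grid in a tangent cone gives an $R$-grid in the space. By a theorem of Kleiner \cite[Theorem A]{Kl}, a CAT(0) space of dimension at least $k$ contains $k$-dimensional $R$-grids for every $R$. We need to prescribe the mesh.

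\begin{lemma}\label{refine}
For all $k,R$ there is $R'$ such that a CAT(0) space containing a $k$-dimensional $R'$-grid of mesh $s'$ contains a $k$-dimensional $R$-grid of every mesh $s\le s'$.
\end{lemma}

\begin{proof}
Otherwise, after scaling, some space $X_i$ contains an $i$-grid of mesh $1/i$ and no $R$-grid of mesh $s_i\le1/i$. The grids converge to an isometric embedding of $[0,1]^k$. Define $F_i:[0,1]^k\to X_i$ by geodesic interpolation between the $2^k$ corners, one coordinate after another. By convexity of the metric, $F_i$ is $(1+o(1))$-Lipschitz in each variable. By uniqueness of geodesics, $F_i$ converges to the same embedding. Hence $\rho(F_i(u),F_i(v))=|u-v|+o(1)$ uniformly.

For $v\in\Z^k$ put
$$\delta_{i,v}(u)=\rho\big(F_i(u),F_i(u+s_iv)\big)/s_i,\qquad E(v)=\lim\int_{[0,1]^k}\delta_{i,v}^2,$$
with $\delta_{i,v}(u)=0$ if $u+s_iv$ is outside the cube. For fixed $v$ these functions are uniformly bounded. The triangle inequality along the lines of direction $v$ gives $\lim\int\delta_{i,v}\ge|v|$. So $E(v)\ge|v|^2$, and equality forces $\delta_{i,v}\to|v|$ in $L^2$.

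Equality holds for the basis vectors, by the Lipschitz bound. In a CAT(0) quadrilateral, the sum of the squared diagonals is at most the sum of the squared sides. Therefore
$$E(v+w)+E(v-w)\le2E(v)+2E(w),$$
and equality for $v$ and $w$ implies equality for $v\pm w$. Thus $\delta_{i,v}\to|v|$ in $L^2$ for every $v$. For almost all $i$ there is then $u$ such that $v\mapsto F_i(u+s_iv)$ is an $R$-grid of mesh $s_i$, a contradiction.
\end{proof}

\begin{lemma}\label{triangle}
A CAT(0) space which is not a tree contains a triangle, not a tripod, such that every ball centred at a vertex contains planar $R$-grids for all $R$.
\end{lemma}

\begin{proof}
Take a triangle which is not a tripod, and at each vertex remove the common initial segment of the two sides. We obtain a triangle whose sides meet only at its three distinct vertices. If a closed ball around a vertex were a tree, the two adjacent sides would form a local geodesic, hence a geodesic, and would coincide with the third side. So these balls have dimension at least $2$, and Kleiner's theorem applies.
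\end{proof}

\begin{lemma}\label{bochner}
There is an absolute constant $R$ such that no Cartan--Hadamard manifold satisfying \eqref{hyp} contains a $3$-dimensional $R$-grid of mesh $1$.
\end{lemma}

\begin{proof}
Suppose that $X_i$ contains an $i$-grid of mesh $1$. Interpolation as above gives smooth maps $F_i:[0,i]^3\to X_i$ with $|dF_i|^2\le3+o(1)$ and $\rho(F_i(u),F_i(v))=|u-v|+o(i)$. On the ball $Q_i$ inscribed in the cube, let $H_i$ be the harmonic map with the same boundary values as $F_i$. It is smooth and minimises energy \cite{Ha}.

The mean of $|dH_i|^2$ is at most $3+o(1)$. For each unit vector $v$, integration along chords shows that the mean of $|dH_i(v)|$ is at least $1-o(1)$. Completing $v$ to an orthonormal basis, we deduce that $|dH_i(v)|\to1$ in mean square. A quadratic form is determined by its values at finitely many vectors. Hence on at least half of $Q_i$ we have $|dH_i(v)|\ge|v|/2$ for all $v$.

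Bochner's formula gives, in any orthonormal coordinates,
$$\tfrac12\Delta|dH_i|^2\ge-\sum_{j\ne k}K(\partial_jH_i,\partial_kH_i)\,|\partial_jH_i\wedge\partial_kH_i|^2\ge0 .$$
On the above half of $Q_i$, condition \eqref{hyp} lets us choose coordinates at each point with $K(\partial_1H_i,\partial_2H_i)\le-1$. There the middle term is at least $1/8$. Take $\chi_i\ge0$ with compact support in the interior of $Q_i$, equal to $1$ on three quarters of its volume, and with $|\Delta\chi_i|=O(i^{-2})$. Then $\int\chi_i\Delta|dH_i|^2\ge\mathrm{vol}(Q_i)/16$. But this integral equals $\int|dH_i|^2\Delta\chi_i=O(i)$, a contradiction.
\end{proof}

\subsection{Admissible actions}

We call a finite subset of a group \emph{non-amenable} if it generates a non-amenable group. Given an integer $m\ge1$, put
$$DT=\{[g,h]:g,h\in B_T(m)\},\qquad [g,h]=ghg^{-1}h^{-1}.$$
The iterate $D^kT$ lies in the $k$-th derived subgroup of $\langle T\rangle$. The operation $D$ commutes with conjugation and with passing to ultralimits.

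\begin{definition}
An isometric action of a group $\Lambda$ on a CAT(0) space $X$ is \emph{admissible}, with constants $R,\mu,m$, if:
\begin{itemize}
\item[(A1)] $X$ contains no $3$-dimensional $R$-grid of mesh $1$;
\item[(A2)] $L(T,x)\ge\mu>0$ for all non-amenable $T\subset\Lambda$ and all $x\in X$;
\item[(A3)] if $T\subset\Lambda$ is non-amenable, so is $DT$.
\end{itemize}
\end{definition}

Lemma \ref{refine} and Kleiner's theorem give at once the following.

\begin{corollary}\label{dim}
Let the spaces $X_i$ satisfy (A1) with the same $R$, and let $Z=\lim(X_i,x_i,\lambda_i)$ with $\lambda_i\ge1$. Then the Euclidean $3$-cubes in $Z$ have bounded size. If $\lambda_i\to\infty$, then $\dim Z\le2$ and no tangent cone of $Z$ contains a Euclidean $3$-cube.
\end{corollary}

\section{Commutators and amenable subgroups}

We check here that the actions in Theorems \ref{main} and \ref{cat} are admissible. We use two theorems of Adams and Ballmann \cite{AB}. An amenable group of isometries of a proper CAT(0) space fixes a point at infinity or preserves a flat. An amenable subgroup of a group acting properly and cocompactly on such a space is virtually $\Z^k$ for some $k$.

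\begin{proposition}\label{admcat}
The action in Theorem \ref{cat} is admissible. If $\dim X\le2$, then after scaling $X$ the constants depend only on the largest order $q$ of a finite subgroup.
\end{proposition}

\begin{proof}
By cocompactness there is $\mu>0$ such that the elements moving any given point by less than $\mu$ generate a finite group. We scale $X$ so that $\mu=1$. If (A1) failed for all $R$, cocompactness would give a $3$-flat. Ultralimits of CAT(0) spaces of dimension at most $2$ have dimension at most $2$ \cite[Lemma 11.1]{Ly}, so for these spaces $R$ is absolute.

For (A3), let $\Gamma=\langle T\rangle$ and suppose that $\langle DT\rangle$ is amenable. Let $N_j$ be generated by the conjugates under $B_T(j)$ of the commutators of elements of $T$. For $2j+1\le m$ it lies in $\langle DT\rangle$. By the flat torus theorem it is then virtually $\Z^k$ with $k\le2$, and acts cocompactly on a $k$-flat. If $m$ is large in terms of $q$, some such groups $N_j,\dots,N_{j+q}$ have the same $k$. Since $N_{j+1}$ contains $tN_jt^{-1}$ for $t\in T^{\pm1}$, the group $\Gamma$ commensurates $N_j$. So it preserves the parallel set $\R^k\times Y$ of the flat.

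If $k=2$, then $Y$ is bounded, so $\Gamma$ preserves a flat and is amenable. If $k\le1$, all the $N_l$ have the same image in $\Isom(\R^k)$, because commutators act by translations and conjugation can only change their sign. The kernel of $N_{j+q}\to\Isom(\R^k)$ is finite, so $[N_{j+q}:N_j]\le q$. Two consecutive groups of the chain therefore coincide. They equal $[\Gamma,\Gamma]$, and again $\Gamma$ is amenable.
\end{proof}

In the rest of this section $X$ satisfies \eqref{hyp} and $\Gamma$ is a finitely generated discrete subgroup of $\Isom(X)$. Call $Z$ a \emph{limit space} if it is obtained from $X$ by finitely many successive unscaled ultralimits, along base points at which the generators have bounded displacement. The group $\Gamma$ acts on $Z$, and $Z$ has no $3$-flat by Lemma \ref{bochner}.

By Rauch's theorem, the exponential maps of $X$ are uniformly bi-Lipschitz on balls of radius $r$, with a constant tending to $1$ as $r\to0$. This passes to limits. So $Z$ is proper and $n$-dimensional, its tangent cones are isometric to $\R^n$, and its geodesics are determined by their initial directions.

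The Margulis lemma \cite{BGS} provides $\mu(n,a)>0$ such that the elements of a discrete group moving a point of $X$ by less than $\mu(n,a)$ generate a virtually nilpotent group. Hence stabilisers in $\Gamma$ of points of $Z$ are locally virtually nilpotent.

Using limits to remove fixed points at infinity is a known device; see \cite[\S2.1]{H+} and the references there.

\begin{lemma}\label{split}
Some limit space contains a closed convex $\Gamma$-invariant set $\R^k\times Y$, with $k\le2$ and $\Gamma$ acting factorwise, with the following properties. The action on $Y$ is minimal, fixes no point at infinity, and preserves no parallel class of flats of positive dimension. If a subgroup $H$ fixes a point of $Y$, its third derived subgroup $H'''$ is locally virtually nilpotent.
\end{lemma}

\begin{proof}
Among all invariant products $\R^k\times Y$ in limit spaces, choose one with $k$ maximal. An invariant parallel class in $Y$ would increase $k$. So would a fixed point at infinity: in the ultralimit along a ray towards it, the ray becomes a line along which every element of $\Gamma$ has bounded displacement.

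A group acting on a finite-dimensional CAT(0) space with no fixed point at infinity has a minimal non-empty closed convex invariant subset \cite{CL}. We replace $Y$ by such a subset. Finally $\Isom(\R^k)'''$ is trivial for $k\le2$, so $H'''$ fixes a point of the limit space.
\end{proof}

\begin{corollary}\label{amenable}
If $\Gamma$ is amenable, then $\Gamma'''$ is locally virtually nilpotent, and $\Gamma$ is elementary amenable of Hirsch length at most $n$.
\end{corollary}

\begin{proof}
By \cite{AB}, $\Gamma$ preserves a flat of $Y$, which must be a point. The Hirsch length of an elementary amenable group is at most its rational cohomological dimension \cite{Hi}. The latter is at most $n$, since $\Gamma$ acts properly on $X$.
\end{proof}

\begin{proposition}\label{admman}
The action on $X$ of a discrete group of isometries is admissible, with constants depending only on $n$ and $a$.
\end{proposition}

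\begin{proof}
Lemma \ref{bochner} and the Margulis lemma give (A1) and (A2). We prove (A3) with $m=8r+1$, where $r=(n+2)^2$. Apply Lemma \ref{split} to $\Gamma=\langle T\rangle$. The map from $\Gamma$ onto its image $\bar\Gamma\subset\Isom(Y)$ has amenable kernel. For $u\in\bar\Gamma$, let $N_j(u)\subset\bar\Gamma$ be generated by the conjugates of $u$ under $B_T(j)$.

\smallskip\noindent\emph{Claim. If $N_r(u)$ is virtually nilpotent, then $u=1$.}

The group $N_r(u)$ is a quotient of a finitely generated amenable subgroup of $\Gamma$, so its Hirsch length is at most $n$. Hence some $n+2$ consecutive groups $N_j(u),\dots,N_{j+n+1}(u)$, with indices at most $r$, have the same Hirsch length. They are commensurable, and $\bar\Gamma$ commensurates them. Let $H$ be a nilpotent subgroup of finite index in $N_j(u)$.

We first show that $H$ fixes a point, following the treatment of normal subgroups in \cite{CM}. The closed convex hulls of the $H$-orbits, and their translates under $\Gamma$, are all at finite Hausdorff distance from one another. So they have a common boundary $B\subset\partial Y$, which is $\Gamma$-invariant. Fix one such hull. All its non-empty closed convex $H$-invariant subsets have boundary $B$.

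If a chain of these subsets had empty intersection, $B$ would be a non-empty finite-dimensional CAT(1) space of radius at most $\pi/2$ \cite[Theorem 1.1 and Proposition 2.1]{CL}. Such a space has a point fixed by all its isometries \cite[Proposition 1.4]{BL}, contrary to Lemma \ref{split}. By Zorn's lemma there is therefore a minimal subset $C$.

Write $C=E\times C'$, where $E$ is Euclidean and $C'$ has no non-trivial isometry of constant displacement \cite[II.6.15]{BH}. By minimality, a central element of the image of $H$ in $\Isom(C')$ has constant displacement. This nilpotent image is thus trivial, and $C=E$ is a flat. Its parallel class is $\Gamma$-invariant, so it is a point.

Consequently $N_{j+n+1}(u)$ has bounded orbits and fixes some $y\in Y$. It acts linearly on the span of the tangent cone of $Y$ at $y$, which is a convex cone in $\R^n$. Two consecutive groups $N_l(u),N_{l+1}(u)$ of our chain have the same fixed subspace. As geodesics are determined by their directions, they have the same fixed set $F\subset Y$. Then $F\subset tF$ for $t\in T^{\pm1}$, and minimality gives $F=Y$. The claim follows.

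\smallskip
Suppose now that $\Gamma$ is not amenable and $\langle DT\rangle$ is amenable. Then $\bar\Gamma$ is not abelian, so some commutator $u_0\in\bar\Gamma$ of two generators is non-trivial. By the claim, $N_r(u)$ is not abelian when $u\ne1$. We can thus choose successively $u_{l+1}\ne1$ in $N_r(u_l)'$, for $l=0,1,2$. Then $N_r(u_3)\subset N_{4r}(u_0)'''$, and $N_{4r}(u_0)$ lies in the image of $\langle DT\rangle$. By Corollary \ref{amenable}, $N_r(u_3)$ is virtually nilpotent, contradicting the claim.
\end{proof}

\section{Small displacement along a plane}

From now on we fix $R,\mu,m$, and all actions are admissible with these constants. The next statement is a Margulis lemma in which the displacement is compared with the size of an almost flat disc, instead of a fixed constant.

\begin{proposition}\label{tree}
Let $T_i$ be non-amenable sets acting on spaces $X_i$. Suppose that $\lambda_i\to\infty$ and $L(T_i,x_i)=O(\lambda_i)$. Then the fixed set of $T$ in $\lim(X_i,x_i,\lambda_i)$ is empty or a tree.
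\end{proposition}

\begin{proof}
Consider a non-amenable set $U$ in any admissible action, and a number $\eta\ge1$. Call $(U,\eta)$ \emph{$j$-wide} if the convex set $\{L(U,\cdot)\le\eta\}$ contains a planar $10$-grid of mesh at least $j\eta$.

If the proposition fails, the fixed set contains a planar $11$-grid. Approximating it in $X_i$, we obtain $j$-wide pairs for every $j$. For each $j$, choose a $j$-wide pair $(U_j,\eta_j)$ with $\eta_j$ less than twice the infimum over all $j$-wide pairs. Denote its space again by $X_j$. Put $K_j=\{L(U_j,\cdot)\le\eta_j\}$, and let $s_j\ge j\eta_j$ be the mesh of the grid.

Let $K$ be the limit of the sets $K_j$ at scale $s_j$, based at points of the grids. It contains a planar $10$-grid, so it violates the four-point condition for trees. Take a triangle in $K$ as in Lemma \ref{triangle}, and let $p$ be one of its vertices.

Every ball of $K$ around $p$ contains planar $R_0$-grids for all $R_0$, and $\eta_j=o(s_j)$. Apply Lemma \ref{refine} to the corresponding balls of $K_j$, and use a diagonal argument. We obtain points $p_j\to p$ which are centres of planar $R_j$-grids of mesh $\eta_j$ in $K_j$, with $R_j\to\infty$. Thus $\lim(X_j,p_j,\eta_j)$ contains a flat plane on which $L(U,\cdot)\le1$.

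The group $\langle U\rangle$ preserves the parallel set $\R^2\times Y$ of this plane. Its elements have bounded displacement on the factor $\R^2$, so they act on it by translations. By Corollary \ref{dim}, $Y$ is bounded, so $\langle U\rangle$ fixes a point of $Y$. Hence $DU$ fixes a point of $\R^2\times Y$. In other words, there are points $p_j'$ with
$$\rho(p_j,p_j')=O(\eta_j)=o(s_j),\qquad L(DU_j,p_j')=o(\eta_j).$$
By (A2) and (A3), this forces $\eta_j\to\infty$.

Do this at all three vertices, and let $\eta_j'$ be the maximum of $1$ and the three numbers $L(DU_j,p_j')$. Then $\eta_j'=o(\eta_j)$. The limit at scale $s_j$ of the convex sets $\{L(DU_j,\cdot)\le\eta_j'\}$ contains our triangle. It is not a tree, so it contains a planar $11$-grid of some mesh $c>0$. For almost all $j$ we have $cs_j\ge cj\eta_j\ge j\eta_j'$, so $(DU_j,\eta_j')$ is $j$-wide. This contradicts the choice of $\eta_j$.
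\end{proof}

\section{Almost invariant measures and convexity}

Let $\nu_i$ be finitely supported probability measures on the spaces $X_i$. We say that sets $T_i$ \emph{almost preserve} $\nu_i$ if $\max_{t\in T_i}\|t\nu_i-\nu_i\|_1\to0$. Consider the convex $1$-Lipschitz functions
$$\phi_{y,y'}(x)=\tfrac12\big(\rho(x,y)+\rho(x,[y,y'])\big),\qquad f_i(x)=\iint\phi_{y,y'}(x)\,d\nu_i(y)\,d\nu_i(y').$$
In this section $Z=\lim(X_i,x_i,\lambda_i)$ with $\lambda_i\to\infty$. We put
$$f(z)=\lim\big(f_i(z_i)-f_i(x_i)\big)/\lambda_i,$$
and we let $M\subset Z$ be the set, possibly empty, on which $f$ is minimal.

Let $\mathcal H$ be the ultraproduct of the Hilbert spaces $L^2(\nu_i\otimes\nu_i;\R^2)$. Define a Lipschitz map $P:Z\to\mathcal H$ by letting $P(z)$ be the class of the functions
$$P_i(z_i):(y,y')\longmapsto\frac1{\lambda_i}\Big(\rho(z_i,y)-\rho(x_i,y),\ \rho(z_i,[y,y'])-\rho(x_i,[y,y'])\Big).$$
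These functions are uniformly bounded for fixed $z$. So if $T_i$ almost preserves $\nu_i$ and acts in the limit, every $t\in T$ satisfies
\begin{equation}\label{inv}
f(tz)-f(tz')=f(z)-f(z'),\qquad\|P(tz)-P(tz')\|=\|P(z)-P(z')\|.
\end{equation}

\begin{lemma}\label{affine}
The restriction of $P$ to $M$ is affine and injective.
\end{lemma}

\begin{proof}
Let $z,z'\in M$, let $w_i$ be the midpoint of $[z_i,z_i']$, and let $w=\lim w_i$. Both components of $P_i(z_i)+P_i(z_i')-2P_i(w_i)$ are non-negative and bounded. Their integrals tend to $0$, because $f$ is constant on $[z,z']$. So they tend to $0$ in $L^2$, and $P$ is affine on $M$.

Suppose that $P(z)=P(z')$ with $z\ne z'$. There are sets $\Omega_i\subset X_i\times X_i$, of measure tending to $1$, on which $P_i(z_i)$, $P_i(z_i')$ and $P_i(w_i)$ differ uniformly by $o(1)$. We may take them symmetric under exchange of the factors.

Choose any sequence $(y_i,y_i')\in\Omega_i$. Let $c_i$ be one of the three sequences $\{y_i\}$, $\{y_i'\}$, $[y_i,y_i']$. The convex function $b_c$ takes the same value at $z,w,z'$, so it is constant on $[z,z']$. We cannot have $w\in\lim c_i$. Otherwise $[z,z']$ would lie in $\lim[y_i,y_i']$, along which $b_y$ has slope $\pm1$.

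The directions $v_y,v_{y'},v_{[y,y']}$ at $w$ are therefore defined. By \eqref{variation} they are orthogonal to both directions of $[z,z']$. In the tangent cone at $w$, each of them spans a flat half-plane with the line tangent to $[z,z']$. So they lie in the slice $\{0\}\times Y$ of the parallel set $\R\times Y$ of this line. If two of them made an angle in $(0,\pi)$, then $Y$ would contain a flat sector, contrary to Corollary \ref{dim}.

Let $p_i$ be the projection of $w_i$ to $[y_i,y_i']$. Then $\rho(w_i,y_i)^2\ge\rho(w_i,p_i)^2+\rho(p_i,y_i)^2$, so the comparison angle at $w_i$ between $y_i$ and $p_i$ is at most $\pi/2$. Hence $\angle(v_y,v_{[y,y']})\le\pi/2$, and the same holds for $y'$. We conclude that, for every sequence in $\Omega_i$,
\begin{equation}\label{same}
v_y=v_{[y,y']}=v_{y'}.
\end{equation}

By Fubini's theorem there are points $y_i^0$ such that
$$\Omega_i'=\{(y,y')\in\Omega_i:(y_i^0,y)\in\Omega_i\}$$
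has measure tending to $1$. Let $\gamma_i$ be the geodesic from $w_i$ to $y_i^0$ with speed $\lambda_i$, and let $\gamma=\lim\gamma_i$. By \eqref{variation} and \eqref{same}, for every sequence in $\Omega_i'$ the function $\frac12(b_y+b_{[y,y']})$ has derivative $-1$ along $\gamma$ at $w$.

On the other hand $w$ minimises $f$. So if $t_i>0$ tends to $0$ slowly enough, then $f_i(\gamma_i(t_i))-f_i(w_i)\ge-\lambda_it_i/4$. The functions $\phi_{y,y'}$ are $1$-Lipschitz, so for almost all $i$ some pair in $\Omega_i'$ satisfies
$$\phi_{y_i,y_i'}(\gamma_i(t))-\phi_{y_i,y_i'}(w_i)\ge-\lambda_it/2$$
at $t=t_i$. By convexity this holds for all $t\ge t_i$. For this sequence the derivative above is at least $-1/2$, a contradiction.
\end{proof}

\begin{proposition}\label{line}
Let $T_i$ be non-amenable sets almost preserving $\nu_i$, with $\lambda_i=L(T_i,x_i)\to\infty$. Suppose that the base point $x$ of $Z$ minimises $L(T,\cdot)+f$. Then $M$ is a $T$-invariant line through $x$, and some element of $\langle T\rangle$ acts on it by a non-trivial translation. In particular $D^2T$ fixes $M$ pointwise.
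\end{proposition}

\begin{proof}
Let $J(z)$ be the unique minimiser of $f+\frac12\rho(z,\cdot)^2$. The map $J$ is $1$-Lipschitz \cite{Ma}, and by \eqref{inv} it commutes with $T$. Thus
$$L(T,Jx)\le L(T,x),\qquad f(Jx)+\tfrac12\rho(x,Jx)^2\le f(x).$$
The hypothesis gives $Jx=x$, and convexity of $f$ then gives $x\in M$. The set $M$ is $T$-invariant by \eqref{inv}. On it $L(T,\cdot)\ge L(T,x)=1$, so $T$ fixes no point of $M$.

The convex set $P(M)$ has dimension at most $2$. Otherwise, geodesic interpolation between the preimages of the corners of a parallelepiped would embed a $3$-cube topologically in $Z$. By \eqref{inv} and Lemma \ref{affine}, the action on $M$ factors through a subgroup of $\Isom(\R^2)$. So $D^3T$ fixes $M$ pointwise, and $M$ is a tree by (A3) and Proposition \ref{tree}.

A tree with a branch point has no injective affine map to a vector space. Hence $M$ is an interval. As $\langle T\rangle$ has no fixed point in it, $M$ is a line and some element translates it.
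\end{proof}

\section{Proof of the main theorem}

Both theorems of the introduction rest on the following statement.

\begin{theo}\label{general}
There is $\varepsilon(R,\mu,m)>0$ such that $\Fol(S)\ge\varepsilon(R,\mu,m)$ for every non-amenable finite set $S$ in a group with an admissible action.
\end{theo}

\begin{proof}
Suppose that $S_i$ are non-amenable sets, acting on spaces $X_i$, with $\Fol(S_i)\to0$. Pushing measures forward to orbits, we get measures $\nu_i$ on $X_i$ almost preserved by $S_i$. Let $k_i\to\infty$ so slowly that $A_i=B_{S_i}(k_i)$ still almost preserves $\nu_i$.

\smallskip\noindent\textbf{Step 1: a line at the scale of $A_i$.}
Choose $x_i$ at which $L(A_i,\cdot)+f_i$ is within $1$ of its infimum, and put $\lambda_i=L(A_i,x_i)$. If $\lambda_i$ were bounded, then $\langle S\rangle$ would have a bounded orbit in $\lim(X_i,x_i,1)$, because $k_i\to\infty$. It would fix a point, contrary to (A2). So $\lambda_i\to\infty$, and Proposition \ref{line} gives an $A$-invariant line $M$ in $Z=\lim(X_i,x_i,\lambda_i)$. Parametrise it by arclength, with $M(0)$ the base point.

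Put
$$T_i=\bigcup_{g\in A_i}g(D^2A_i)g^{-1},\qquad N_i=D^4A_i,\qquad d=4m^2+2 .$$
The sets $T_i$ and $N_i$ are non-amenable, and
\begin{equation}\label{conj}
g^{-1}N_ig\subset D^2T_i\quad\text{for all }g\in A_i.
\end{equation}
Each element of $T_i$ is the commutator of two elements of $B_{A_i}(d)$ which are products of at most $m$ commutators of words of bounded length. In the limit these two elements act on $M$ by translations. So $T$ fixes $M$ pointwise. Also, $T_i$ almost preserves $\nu_i$.

\smallskip\noindent\textbf{Step 2: a long segment of small displacement.}
The points $M(\pm10d)$ minimise $L(T,\cdot)+f$ on $Z$. Represent them by $q_i^\pm$, and put $\Phi_i=L(T_i,\cdot)+f_i$. On the closed ball of radius $\lambda_i$ around $q_i^\pm$ we have $\Phi_i\ge\Phi_i(q_i^\pm)-\delta_i^2\lambda_i$, for some positive $\delta_i\to0$. Ekeland's variational principle \cite{Ek} gives points $p_i^\pm$, within $\delta_i\lambda_i$ of $q_i^\pm$, such that on this ball
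$$\Phi_i\ge\Phi_i(p_i^\pm)-\delta_i\,\rho(p_i^\pm,\cdot).$$
Put $\eta_i^\pm=L(T_i,p_i^\pm)=o(\lambda_i)$. By symmetry we may assume that $\eta_i:=\eta_i^+\ge\eta_i^-$.

For either sign, if $\eta_i^\pm\to\infty$, then Proposition \ref{line} applies to $T_i$ in $\lim(X_i,p_i^\pm,\eta_i^\pm)$ and gives $L(D^2T_i,p_i^\pm)=o(\eta_i^\pm)$. Otherwise $L(D^2T_i,p_i^\pm)=O(1)$. By convexity, along the segment $c_i=[p_i^-,p_i^+]$ we have
\begin{equation}\label{theta}
L(D^2T_i,\cdot)\le\theta_i,\qquad\text{where }1\le\theta_i=o(\eta_i)+O(1).
\end{equation}
Parametrise $c_i$ by arclength from its midpoint, so that $c_i(\lambda_it)\to M(t)$.

\smallskip\noindent\textbf{Step 3: the segment is almost invariant.}
We claim that
\begin{equation}\label{tube}
\sup\big\{\rho(gc_i(t),c_i):g\in A_i,\ |t|\le9d\lambda_i\big\}=O(\theta_i).
\end{equation}
Let the supremum $\sigma_i$ be attained at $(g_i,t_i)$, and suppose that $\sigma_i/\theta_i\to\infty$. The limit of $g_i$ preserves $M$ and moves $M(0)$ by at most $1$. So the non-negative convex function $t\mapsto\rho(g_ic_i(t),c_i)$ is $o(\lambda_i)$ for $|t|\le(10d-1)\lambda_i$. Hence $\sigma_i=o(\lambda_i)$, and the slope of this function is $o(1)$ for $|t-t_i|\le\lambda_i$.

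In $\lim(X_i,g_ic_i(t_i),\sigma_i)$, the segments $c_i$ and $g_ic_i$ therefore converge to two complete lines at constant distance $1$. These bound a flat strip. By \eqref{conj} and \eqref{theta}, $L(N_i,\cdot)\le\theta_i$ on both segments, so $N$ fixes the strip. Since $\sigma_i\to\infty$, this contradicts Proposition \ref{tree} and proves \eqref{tube}.

Applying \eqref{tube} at most $d$ times, we get $\rho(gc_i(t),c_i)=O(\theta_i)$ for $g\in B_{A_i}(d)$ and $|t|\le7d\lambda_i$. The induced map on parameters preserves distances up to $O(\theta_i)$, so it is within $O(\theta_i)$ of a map $t\mapsto\pm t+\tau_g$, with $|\tau_g|\le(d+o(1))\lambda_i$. The sign is $+$ for elements acting on $M$ by translations in the limit. Since translations commute, the description of $T_i$ in Step 1 gives
\begin{equation}\label{middle}
L(T_i,c_i(0))=O(\theta_i).
\end{equation}

\smallskip\noindent\textbf{Step 4: conclusion.} There are two cases.

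\emph{Case 1: $\eta_i$ is bounded.} Then $\theta_i$ is bounded. In $\lim(X_i,c_i(0),1)$ the segments $c_i$ converge to a line, with parallel set $\R\times Y$. The sets $U_i=D^2S_i\subset T_i$ have displacement at most $\eta_i$ along $c_i$. So $\langle U\rangle$ preserves $\R\times Y$ and acts on $\R$ by translations.

Every word of fixed length in $U_i$ belongs to $A_i$ for almost all $i$. By \eqref{tube}, $\langle U\rangle$ has a bounded orbit in $Y$, hence a fixed point there. Then $DU$ fixes a point of $\R\times Y$, contrary to (A2) and (A3).

\emph{Case 2: $\eta_i\to\infty$.} Then $\theta_i=o(\eta_i)$. In $\lim(X_i,p_i^+,\eta_i)$, let $M^+$ be the line given by Proposition \ref{line}. The segments $[p_i^+,c_i(0)]$ converge to a ray starting on $M^+$, whose Busemann function is
$$b(z)=\lim\big(\rho(z_i,c_i(0))-\rho(p_i^+,c_i(0))\big)/\eta_i .$$
By \eqref{middle}, $T$ preserves $b$ and fixes the endpoint of the ray. The restriction of $b$ to $M^+$ is convex and periodic, hence constant.

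The set $D^2T$ fixes $M^+$ pointwise and fixes the endpoint, so it fixes the ray. By Proposition \ref{tree}, the line and the ray lie in a convex subset which is a tree. But a Busemann function on a tree is not constant on any non-trivial segment. This contradiction ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\Gamma$ is not amenable, apply Proposition \ref{admman}, Theorem \ref{general} and \eqref{folent}.

If $\Gamma$ is amenable, it is elementary amenable of Hirsch length at most $n$ by Corollary \ref{amenable}. Moreover, every locally finite subgroup $H$ of $\Gamma$ is finite. Indeed, choose a finite subgroup of $H$ whose fixed submanifold has the least dimension. All larger finite subgroups have the same fixed set, so $H$ fixes a point, and $H$ is discrete. Proposition \ref{solv} below now applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cat}]
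Amenable subgroups of $\Lambda$ are virtually abelian by \cite{AB}. For the others, apply Proposition \ref{admcat}, Theorem \ref{general} and \eqref{folent}.
\end{proof}

\section{Appendix}

Amenable groups of exponential growth do occur under \eqref{hyp}, for instance the cusp groups of Hilbert modular surfaces. We treat them by the classical reduction to affine groups (see \cite{Os,Br1}), keeping track of the constants.

\begin{proposition}\label{solv}
For every $n$ there is $c(n)>0$ with the following property. Let $\Gamma$ be a finitely generated elementary amenable group of Hirsch length at most $n$, whose locally finite subgroups are finite. Then $\Gamma$ is virtually nilpotent or $\Ent(\Gamma)\ge c(n)$.
\end{proposition}

\begin{proof}
We may divide by the largest locally finite normal subgroup, which is finite. By \cite{HL,We}, $\Gamma$ then has a subgroup $G$, of index at most some $d=d(n)$, whose commutator subgroup $N$ is torsion-free and nilpotent. For any finite generating set $S$ of $\Gamma$, the set $\Sigma=G\cap B_S(2d-1)$ generates $G$. The abelian group $G/N$ acts on $V=(N/N')\otimes\Q$, and $\dim V\le n$.

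Suppose that all eigenvalues of the elements of $\Sigma$ are roots of unity. Then a finite index subgroup containing $N$ acts unipotently on $V$, hence on the rational Lie algebra of $N$. This subgroup is nilpotent.

Otherwise there are a non-zero $\Q$-linear map $\psi:V\to\overline\Q$, a character $\chi$ of $G$ with $\psi(gv)=\chi(g)\psi(v)$, and $s\in\Sigma$ such that $\chi(s)$ is not a root of unity. Put $\beta(g)=\psi([s,g])$. Then $\beta(gh)=\beta(g)+\chi(g)\beta(h)$, so $g\cdot z=\chi(g)z+\beta(g)$ defines an affine action. On $N$ we have $\beta=(\chi(s)-1)\psi\ne0$, so $\beta(t)\ne0$ for some $t\in\Sigma$. Thus $s$ and $tst^{-1}$ are homotheties of ratio $\chi(s)$ with the distinct centres $0$ and $\beta(t)$.

The number $\chi(s)$ has degree at most $n$. If it is not an algebraic unit, then $|\chi(s)^e|<1$ for some ultrametric absolute value and some $e=\pm1$. If it is a unit, we use Kronecker's theorem and the finiteness of the set of algebraic integers of bounded degree with bounded conjugates. They give a complex embedding with $|\chi(s)^e|<1/2$ for some $e$ with $|e|\le e(n)$.

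In both cases $\chi(s)^e$ is not a root of a non-zero polynomial with coefficients in $\{0,\pm1\}$. Hence $s^e$ and $ts^et^{-1}$ generate a free semigroup, and
$$\Ent_S(\Gamma)\ge\frac{\log2}{(2d-1)(e(n)+2)} .\qedhere$$
\end{proof}

\end{document}
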